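\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\title{On unique realisations of graphs in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\val}{val}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\maketitle

\begin{abstract}
\noindent A graph is globally rigid in $\R^d$ if its generic realisations can be recovered, up to congruence, from their edge lengths. Such graphs have been characterised combinatorially for $d\le2$. In this paper, we settle the case $d=3$.

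Our first result states that a graph on $n\ge5$ vertices is globally rigid in $\R^3$ if and only if it is $4$-connected, it is not $K_{5,5}$, and every non-trivial $2$-thin, $4$-shellable family of vertex sets has value at least $3n-5$.

Our second result is that Hendrickson's conjecture holds for $5$-connected graphs with exactly one exception: every $5$-connected redundantly rigid graph other than $K_{5,5}$ is globally rigid in $\R^3$.
\end{abstract}

\section{Introduction}

A bar-joint framework consists of a graph and a position in $\R^d$ for each of its vertices. It is globally rigid if the lengths of its edges determine the distances between all pairs of vertices. Connelly \cite{con05} and Gortler, Healy and Thurston \cite{ght} showed that, for generic positions, this property depends only on the graph and can be read off from the equilibrium stresses. Their criterion is algebraic. Describing the globally rigid graphs in combinatorial terms is one of the main problems of rigidity theory; see \cite{survey} for a survey.

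Hendrickson \cite{hend} proved that a globally rigid graph on at least $d+2$ vertices is $(d+1)$-connected and redundantly rigid, and he conjectured the converse. The conjecture is true on the line and, by a theorem of Jackson and Jord\'an \cite{jj}, in the plane. In three dimensions, characterisations are known for special classes, including body-bar \cite{cjw} and body-hinge frameworks \cite{jkt}. Cruickshank, Kir\'aly, Schulze and Tanigawa \cite{ckst} recently extended the redundancy condition and the body-bar theorem to frameworks with symmetry. There are also sufficient conditions, such as vertex-redundant rigidity \cite{tan}, $12$-connectivity \cite{vil}, and $5$-connectivity for graphs in which every edge lies in a $K_5$ \cite{jjv}, and vertex splitting is now known to preserve global rigidity \cite{cru}. The problem for arbitrary graphs has remained open.

Two kinds of counterexample to Hendrickson's conjecture are known in $\R^3$. The first is the graph $K_{5,5}$, found by Connelly \cite{con91}. The second comes from the body-hinge structures of Jord\'an, Kir\'aly and Tanigawa \cite{jkt}. A typical example is a ring of six copies of $K_5$ in which consecutive copies share an edge. It is $4$-connected and redundantly rigid, but all of its redundancy lies inside the individual copies.

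Our first main result, Theorem~\ref{thm:main}, shows that these two phenomena account for every failure of the conjecture in $\R^3$. We express the second one by the count which Clinch, Jackson and Tanigawa \cite{cjt} used to describe the $C_2^1$-cofactor matroid. This count assigns a value to each $2$-thin, $4$-shellable family of vertex sets, and the value is an upper bound on the rank of the rigidity matrix. We prove that a $4$-connected graph on $n$ vertices, other than $K_{5,5}$, is globally rigid exactly when every non-trivial family has value strictly greater than $3n-6$.

Our second main result, Theorem~\ref{thm:five}, is a consequence: $K_{5,5}$ is the only $5$-connected redundantly rigid graph which is not globally rigid in $\R^3$.

The planar theory rests on vertices of degree $d+1$. In three dimensions a circuit of the rigidity matroid may have minimum degree five, and deleting a vertex of degree five leaves its neighbours free to move. The main difficulty is that their motion may be degenerate, as it is in $K_{5,5}$. We classify the relevant degenerate motions by an exchange and discharging argument. This also supplies the facts about local rigidity that we need, so our results do not depend on the conjectured equality of the rigidity and cofactor matroids; see Remark~\ref{rem:dress}. We then study a maximal graph which is not globally rigid. A vertex of degree five which cannot be eliminated forces this graph to have exactly two realisations, and a Galois argument shows that there is then too little room for such vertices.

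The paper is organised as follows. Section~\ref{sec:prelim} sets up the notation and examines motions on five vertices. Section~\ref{sec:cliques} studies graphs whose stresses are generated by cliques. Section~\ref{sec:exc} classifies the degenerate motions, and Section~\ref{sec:main} proves the two main results. Section~\ref{sec:future} contains further questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Background on rigidity}

Graphs are finite and simple. We write $K(X)$ for the complete graph on $X$, $K(A,B)$ for the complete bipartite graph with sides $A$ and $B$, and $N(v)$ and $N[v]$ for the open and closed neighbourhoods of $v$. A \emph{clique} is a set of pairwise adjacent vertices.

Let $r(G)$ be the rank of $G=(V,E)$ in the generic $3$-dimensional rigidity matroid. The terms \emph{independent}, \emph{circuit} and \emph{bridge} refer to this matroid. The \emph{closure} $\cl(G)$ is the graph on $V$ whose edges are the pairs $ij$ with $r(G+ij)=r(G)$, and $G$ is \emph{closed} if $G=\cl(G)$. For $|V|\ge3$ we have $r(G)\le3|V|-6$, and $G$ is \emph{rigid} if equality holds. It is \emph{redundantly rigid} if it is rigid and has no bridge. It is \emph{globally rigid} if, for generic $p:V\to\R^3$, every realisation in $\R^3$ with the same edge lengths as $p$ is congruent to $p$.

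We use the following standard facts \cite{br,whi96}. Circuits are $2$-connected and have minimum degree at least four. The union of two rigid graphs with three common vertices is rigid. The graphs $K_5$ and $K_{5,5}$ are rigid circuits. A circuit on $n$ vertices has at most $3n-5$ edges, so it has a vertex of degree at most five.

Put $c_G(v)=r(G)-r(G-v)$. Every basis of $G$ has at least $c_G(v)$ edges at $v$, and hence
\begin{equation}\label{eq:csum}
\sum_{v\in V}c_G(v)\le2r(G).
\end{equation}

\subsection{Homogeneous coordinates}

Fix a \emph{generic} map $x:V\to\C^4$, that is, one whose coordinates are algebraically independent over $\Q$. We regard maps $V\to\C^4$ as $|V|\times4$ matrices. We identify vectors with linear forms by the bilinear dot product, and symmetric matrices with quadratic forms. We write $a\odot b=ab^\top+ba^\top$ and $\langle A,B\rangle=\sum_{i,j}A_{ij}B_{ij}$.

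For a scalar or vector valued map $f$ on $V$ and $\lambda\in\C^V$, put $f(\lambda)=\sum_i\lambda_if_i$. A \emph{dependency} is a vector $\lambda$ with $x(\lambda)=0$. The space $D(X)$ of dependencies supported on $X$ has dimension $\max\{0,|X|-4\}$. In particular, a five-set has a unique dependency up to scale, and its five entries are non-zero. We call $f$ \emph{linear on $X$} if $f_i$ is a linear function of $x_i$ for $i\in X$, or equivalently if $f(\lambda)=0$ for all $\lambda\in D(X)$.

A \emph{stress} of $G$ is a symmetric $V\times V$ matrix $\Omega$, supported on the edges and the diagonal, with $\Omega x=0$. Its rows are dependencies, and so is $\Omega f$ for every $f\in\C^V$. Let $S(G)$ be the space of stresses, and put $S(X)=S(K(X))$. The \emph{shared stress kernel} is
\[
\cK(G)=\{f\in\C^V:\Omega f=0\text{ for all }\Omega\in S(G)\}.
\]
Rescaling each $x_i$ to the form $(1,p_i)$ turns our stresses into the usual stress matrices of a generic framework in three dimensions. Thus $\dim S(G)=|E|-r(G)$, and the $v$-th rows of the stresses form a space of dimension $\deg(v)-c_G(v)$.

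The \emph{strain} of a map $m:V\to\C^4$ is the symmetric matrix
\[
e(m)_{ij}=x_i\cdot m_j+x_j\cdot m_i .
\]
We call $m$ a \emph{motion} of $G$ if $e(m)$ vanishes on the edges and the diagonal, and we write $\cM(G)$ for the space of motions. A motion has zero strain if and only if it is \emph{trivial}, that is, $m_i=Ax_i$ for a skew-symmetric matrix $A$. A pair $ij$ lies in $\cl(G)$ if and only if $e(m)_{ij}=0$ for all $m\in\cM(G)$.

A symmetric matrix satisfies $\Omega x=0$ if and only if it is orthogonal to all strains. By linear duality, a matrix which is orthogonal to the strains of all motions of $G$ can be changed on $E$ and the diagonal so that it annihilates $x$. Similarly, a matrix orthogonal to $S(G)$ agrees with some strain on $E$ and the diagonal.

A map $x':V\to\C^4$ is \emph{equivalent} to $x$ if $x'_i\cdot x'_j=x_i\cdot x_j$ whenever $ij\in E$ or $i=j$. It is \emph{congruent} to $x$ if this holds for all $i,j$. These are the usual notions for the cone over $G$, with its apex at the origin. The next theorem therefore combines the stress criterion \cite{con05,ght} with the invariance of generic global rigidity under coning \cite{cw} and under passing from $\R$ to $\C$ \cite{gt}. Its last sentence is due to Connelly \cite{con05}; see \cite[Section~2]{gar} for the complex versions.

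\begin{theorem}\label{thm:ght}
For a graph $G$ on at least five vertices, the following are equivalent:
\begin{enumerate}
\item $G$ is globally rigid;
\item $\dim\cK(G)=4$;
\item every map equivalent to $x$ is congruent to $x$.
\end{enumerate}
For any graph $G$, the columns of a map equivalent to $x$ belong to $\cK(G)$.
\end{theorem}

We use genericity in two ways. First, any two generic maps are related by an automorphism of $\C$. Hence a property of all motions of $G$ persists when one point $x_w$ is moved to another generic position, while $\cM(G-w)$ does not change. Second, a derivation $\partial$ of $\C$ can be chosen with any prescribed value of $\partial x$. The second part of the next lemma is a form of the linearity of contact loci used in \cite{ght}.

\begin{lemma}\label{lem:diff}
Let $G$ be a graph.
\begin{enumerate}
\item If $\Omega\in S(G)$ and $\langle\partial\Omega,e(m)\rangle=0$ for every derivation $\partial$, then $\Omega m=0$. In particular, $\Omega m=0$ if $e(m)$ vanishes on the support of $\Omega$.
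\item If $f,f'\in\cK(G)$, then $f\odot f'$ agrees on the edges and the diagonal with $e(m)$ for some $m$ whose columns belong to $\cK(G)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Differentiating $\Omega x=0$ gives $\langle\partial\Omega,e(m)\rangle=-2\sum_i(\Omega m)_i\cdot\partial x_i$. Since $\partial x$ is arbitrary, part 1 follows. In part 2, the matrix $f\odot f'$ is orthogonal to $S(G)$, so it agrees with some $e(m)$ on the edges and the diagonal. For every stress $\Omega$ we have
$\langle\partial\Omega,e(m)\rangle=2f^\top(\partial\Omega)f'=-2f^\top\Omega\,\partial f'=0$,
and part 1 applies.
\end{proof}

\subsection{Motions on five vertices}

Suppose that a motion $m$ is linear on a set $N$ of four or five vertices. This is automatic when $|N|=4$. Write $m_i=L_mx_i$ for $i\in N$, and define a quadratic form and linear forms on $\C^4$ by
\[
Q_m(y)=y\cdot L_my,\qquad b_j(m)=m_j+L_m^\top x_j\quad(j\in V).
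\]
Then $m$ is trivial on $N$ if and only if $Q_m=0$, and
\begin{equation}\label{eq:Qb}
Q_m(x_i)=0,\qquad e(m)_{ij}=b_j(m)\cdot x_i,\qquad Q_m(x_j)=b_j(m)\cdot x_j\qquad(i\in N,\ j\in V).
\end{equation}

Now add a new vertex $w$ with neighbourhood $N$ at the position $y$. If $|N|\le3$, then every motion extends to $w$. If $|N|\ge4$ and $m$ is linear on $N$, then the edges at $w$ force $m_w=-L_m^\top y$, and $m$ extends if and only if $Q_m(y)=0$.

Suppose that $|N|=5$, let $\lambda$ be its dependency, and let $m$ be any motion. The \emph{strain of $m$ on $N$} is the quadratic form $e(\omega)=2\,x(\omega)\cdot m(\omega)$ on $\C^N$. It has zero diagonal and vanishes at $\lambda$. Put
\[
\ell_e(\omega)=\sum_{i,j\in N}e_{ij}\lambda_i\omega_j=m(\lambda)\cdot x(\omega).
\]
Thus $m$ is linear on $N$ if and only if $\ell_e=0$. Writing $y=x(\omega)$, we see that $m$ extends to $w$ if and only if
\begin{equation}\label{eq:ext}
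\ell_e(\omega)=0\quad\text{and}\quad e(\omega)=0.
\end{equation}

The next lemma describes the classical motion of $K_{4,5}$ along a quadric \cite{br,whi84}.

\begin{lemma}\label{lem:brace}
Let $N$ be a five-set which is not a clique of $\cl(H)$, and let $B$ be a four-set. The following are equivalent:
\begin{enumerate}
\item $B\cap N=\emptyset$ and $K(B,N)\subseteq\cl(H)$;
\item every motion $m$ of $H$ is linear on $N$ and has $b_j(m)=0$ for all $j\in B$.
\end{enumerate}
In this case the forms $Q_m$ are the multiples of the unique quadric through the nine points of $B\cup N$, and $\cl(H)[B\cup N]=K(B,N)$.
\end{lemma}
\begin{proof}
Condition 1 gives $m(\lambda)\cdot x_j=\sum_i\lambda_ie(m)_{ij}=0$ for all $j\in B$. So $m(\lambda)=0$, and condition 2 follows from \eqref{eq:Qb}.

Assume condition 2, and let $s=|B\cap N|$. Then $Q_m$ is singular at the $s$ common points and passes through $9-2s$ other generic points. For $s=1,2,3,4$, the quadrics singular at $s$ points form a space of dimension $6,3,1,0$, which is less than $9-2s$. As some $Q_m$ is non-zero, $s=0$, and condition 1 follows from \eqref{eq:Qb}. Finally, for $i,j$ on the same side, $e(m)_{ij}=\pm Q_m(x_i+x_j)$, and the quadric through nine generic points contains no line joining two of them.
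\end{proof}

In this situation we say that $B$ \emph{braces} $N$ in $H$. The quadric is non-singular, and by genericity it passes through no vertex outside $B\cup N$.

\begin{lemma}\label{lem:ratio}
Let $p\ne0$ and $q$ be linear maps from a vector space to a polynomial ring. Suppose that the functionals $m\mapsto p(m)(y)$ and $m\mapsto q(m)(y)$ are linearly dependent for a Zariski dense set of points $y$. Then $q=hp$ for a fixed rational function $h$. If $p$ takes two coprime values, then $h$ is a polynomial.
\end{lemma}
\begin{proof}
We have $p(m)q(m')=p(m')q(m)$ for all $m,m'$. Take $h=q(m')/p(m')$, where $p(m')\ne0$. The denominator of $h$ divides every value of $p$.
\end{proof}

\begin{lemma}\label{lem:fivepts}
Let $M$ be a space of strains on a five-set $N$, with $\dim M\ge2$. Suppose that the two conditions \eqref{eq:ext} have rank at most one on $M$ for a Zariski dense set of $\omega$. Then one of the following holds:
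\begin{enumerate}
\item[(i)] $\ell_e=0$ for all $e\in M$;
\item[(ii)] all members of $M$ vanish on a fixed four-subset of $N$;
\item[(iii)] for some labelling $N=\{1,\dots,5\}$ and some linear form $\beta$ on $\C^N$ with support $\{4,5\}$ and $\beta(\lambda)\neq0$,
\[
M=\{\alpha\beta:\alpha\text{ is a linear form supported on }\{1,2,3\},\ \alpha(\lambda)=0\}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that (i) fails. By Lemma~\ref{lem:ratio}, $e=\ell_e\beta$ for a fixed rational function $\beta$. So the forms $\ell_e$ span a space of dimension at least two, and $\beta$ is a linear form. Since $e$ has zero diagonal, $\ell_e$ and $\beta$ have disjoint supports. As $\ell_e(\lambda)=0$, the support of $\beta$ has size at most two. Size one gives (ii). Size two gives (iii), where $\beta(\lambda)\ne0$ because polarising $e=\ell_e\beta$ at $\lambda$ yields $2\ell_e=\beta(\lambda)\ell_e$.
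\end{proof}

\section{Stresses generated by cliques}\label{sec:cliques}

\subsection{Shellable families}

Throughout, a \emph{family} is a possibly empty collection $\cX$ of subsets of $V$, each of size at least five. It is \emph{$2$-thin} if any two members share at most two vertices. It is \emph{$4$-shellable} if it has an ordering $X_1,\dots,X_k$ in which each set
\[
T_i=X_i\cap(X_1\cup\dots\cup X_{i-1})
\]
has at most four elements. For a pair $h$ of vertices, let $\deg_\cX(h)$ be the number of members containing $h$. Following \cite{cjt}, we define the \emph{value} of $\cX$ in $G=(V,E)$ by
\[
\val_G(\cX)=|\{h\in E:\deg_\cX(h)=0\}|+\sum_{X\in\cX}(3|X|-6)-\sum_{h:\,\deg_\cX(h)\ge2}(\deg_\cX(h)-1).
\]
For the ring of six copies of $K_5$ from the introduction, the six copies have value $54-6=3\cdot18-6$.

\begin{lemma}\label{lem:split}
Let $X_1,\dots,X_k$ be a $4$-shellable ordering of $\cX$.
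\begin{enumerate}
\item If $\Omega_i\in S(X_i)$ and $(\sum_i\Omega_i)f=0$, then $\Omega_if=0$ for all $i$. In particular, the sum of the spaces $S(X_i)$ is direct.
\item Let $G^+=G\cup\bigcup_iK(X_i)$. Then $r(G^+)\le\val_G(\cX)$, with equality if and only if $S(G^+)=\bigoplus_iS(X_i)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $i$ is the largest index with $\Omega_if\ne0$, then $\Omega_if$ is a non-zero dependency supported on $T_i$, which is impossible. Part 2 follows since $\val_G(\cX)=|E(G^+)|-\sum_i\dim S(X_i)$.
\end{proof}

Let $\cX(G)$ be the family of maximal cliques of $G$ of size at least five. We call $G$ \emph{clique-stressed} if, for every $W\subseteq V$, the space $S(G[W])$ is spanned by the stresses of the copies of $K_5$ in $G[W]$. We shall obtain a shelling by repeatedly deleting a vertex which lies in only one clique, as is done for the cofactor matroid in \cite{cjt}. This needs the following counting lemma, whose proof is given in Appendix~\ref{app}.

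\begin{lemma}\label{lem:count}
Every non-empty graph $Z$ without bridges or isolated vertices has a vertex $v$ with $c_Z(v)\le4$.
\end{lemma}

\begin{lemma}\label{lem:shell}
Let $G$ be clique-stressed and let $\cX(G)$ be $2$-thin. Suppose that there is a symmetric matrix $\Delta$, with columns in $\cK(G)$, whose zero entries are exactly those on the edges and the diagonal. Then $\cX(G)$ is $4$-shellable.
\end{lemma}
\begin{proof}
Let $W\subseteq V$, and call $X\in\cX(G)$ \emph{live} if $|X\cap W|\ge5$. Suppose that some member is live. We show that some vertex of $W$ lies in exactly one live member.

Let $Z$ be the union of the graphs $K(X\cap W)$ over the live members, and take $v$ as in Lemma~\ref{lem:count}. Let $Y_1,\dots,Y_k$ be the sets $X\cap W$ for the live members containing $v$, and let $U$ be their union. The $v$-th rows of the stresses of $Z$ lie in $D=\sum_jD(Y_j)$, so
\[
\dim\C^U/D\le c_Z(v)+1\le5 .
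\]
The matrix $\Delta$ induces a quadratic form on $\C^U/D$, which vanishes on the four-dimensional image $A_j$ of each $\C^{Y_j}$. Suppose that $k\ge2$. No union of two of the sets $Y_j$ is a clique, so the $A_j$ are distinct and the form is non-zero. A non-zero quadratic form vanishes on at most two hyperplanes, so $k=2$. But then $\dim\C^U/D\ge8-|Y_1\cap Y_2|\ge6$. Hence $k=1$.

Starting from $W=V$, delete such vertices one at a time until no member is live. List the members in the reverse of the order in which they cease to be live. Then $T_i$ is contained in the four vertices which remain in $X_i$ at the moment when it ceases to be live.
\end{proof}

\subsection{Stresses of closed graphs}

In this subsection, $F$ is a closed, clique-stressed graph. The family $\cX(F)$ is $2$-thin because $F$ is closed. The strain of a general motion of $F$ satisfies the hypothesis of Lemma~\ref{lem:shell}, by Lemma~\ref{lem:diff}. So $\cX(F)$ has a $4$-shellable ordering $X_1,\dots,X_k$, and $S(F)=\bigoplus_iS(X_i)$.

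\begin{lemma}\label{lem:strain}
Let $\Omega\in S(F)$, and let $\Delta$ be a symmetric matrix with zero diagonal and $\Omega\Delta=0$. Let $J$ be the graph formed by the edges $uv$ with $\Omega_{uv}\Delta_{uv}\ne0$, and suppose that $J$ is non-empty.
\begin{enumerate}
\item If $J$ has four vertices, then they form a clique of $F$.
\item If $J$ has at most nine vertices, then some triangle of $F$ contains two edges of $J$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\Omega=\sum_i\Omega_i$ with $\Omega_i\in S(X_i)$, and define $J_i$ from $\Omega_i$ in the same way as $J$. By Lemma~\ref{lem:split}, $\Omega_i\Delta=0$. The diagonal of this equation says that the weights $(\Omega_i)_{uv}\Delta_{uv}$ sum to zero at each vertex. Hence a non-empty $J_i$ has minimum degree at least two and is not a triangle, so it has at least four vertices. The same applies to $J$.

Let $W$ be the vertex set of $\bigcup_iJ_i$, and write $c=c_{F[W]}$. For $v\in W$, let $Y_1,\dots,Y_{k(v)}$ be those sets $X_i\cap W$ which contain $v$ and have size at least four, listed in the shelling order. Let $p_j$ be the number of vertices of $Y_j-v$ which lie in an earlier set of this list. Then $p_j\le\min\{j-1,3\}$. The $v$-th rows of the stresses of $F[W]$ lie in $\sum_jD(Y_j)$, and hence
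\[
c(v)\ge\sum_j(|Y_j|-1-p_j)-\sum_j(|Y_j|-4)=\sum_j(3-p_j).
\]
Thus $c(v)$ is at least $3$, $5$ or $6$ when $k(v)$ is at least $1$, $2$ or $3$, respectively.

Let $v\in W\setminus V(J)$, and take two edges at $v$ in some $J_i$. Neither belongs to $J$, so each lies in another graph $J_{i'}$. These two further indices are distinct by $2$-thinness. So $k(v)\ge3$ and $c(v)\ge6$. On the other hand, \eqref{eq:csum} gives
\[
\sum_{v\in W}c(v)\le2r(F[W])\le6|W|-12 .
\]
If $J$ has four vertices, then equality holds throughout. So $F[W]$ is rigid and closed, and hence complete. If no triangle contains two edges of $J$, then $k(v)\ge2$ for all $v\in V(J)$, and the inequality forces $|V(J)|\ge12$.
\end{proof}

We need two applications of this lemma.

\begin{lemma}\label{lem:minor}
Let $I$ and $I'$ be disjoint pairs of vertices of a graph $H$, and suppose that $F=\cl(H\cup K(I,I'))$ is clique-stressed. Let $\varepsilon(m)$ be the $I\times I'$ block of $e(m)$. Suppose that $z\in\C^I$ and $z'\in\C^{I'}$ have no zero entry, that $z^\top\varepsilon(m)z'=0$ for all $m\in\cM(H)$, and that some $m\in\cM(H)$ satisfies
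\[
\varepsilon(m)\ne0,\qquad z^\top\varepsilon(m)=0,\qquad\varepsilon(m)z'=0 .
\]
Then $I\cup I'$ is a clique of $F$.
\end{lemma}
\begin{proof}
By duality, some $\Omega\in S(F)$ agrees with $z\odot z'$ outside $E(H)$ and the diagonal. For the special motion $m$, all four entries of $\varepsilon(m)$ are non-zero, and
\[
\tfrac12\langle\partial\Omega,e(m)\rangle=(\partial z)^\top\varepsilon(m)z'+z^\top\varepsilon(m)\,\partial z'=0
\]
for every derivation $\partial$. So $\Omega m=0$ by Lemma~\ref{lem:diff}, and hence $\Omega\,e(m)=0$. Apply Lemma~\ref{lem:strain} with $\Delta=e(m)$, for which $J=K(I,I')$.
\end{proof}

\begin{lemma}\label{lem:K55}
Let $H$ be independent, let $F=\cl(H)$ be clique-stressed, and suppose that $B$ braces $N$ in $H$. Let $G$ be obtained from $H$ by adding a vertex $w$ with neighbourhood $N$. Let $\lambda$ and $\mu$ be the dependencies of $N$ and $B+w$, and let $\Omega$ be a stress of $G$ whose $w$-th row is $\lambda$.
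\begin{enumerate}
\item If $\Omega f=0$, then $f(\mu)=0$.
\item If a symmetric matrix $\Delta$ vanishes on $E(G)$ and the diagonal, and $\Omega\Delta=0$, then $\Delta$ vanishes on $K(B,N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Scale so that $\mu_w=1$ and one entry of $\lambda$ is $1$. The matrix $\Omega-\lambda\odot\mu$ is a stress of $F$, so it equals $\sum_i\Omega_i$ with $\Omega_i\in S(X_i)$.

Let $\Omega f=0$, so that in particular $f(\lambda)=0$. Choose $a\in\C^4$ outside the span of any two of the points $x_v$, and choose a derivation with $\partial x_v=f_va$ for all $v$. Then $\partial\lambda$ is a dependency with at most four non-zero entries, so $\partial\lambda=0$. Also $\partial\Omega$ is a stress, and its $w$-th row is zero. As $H$ is independent, $\partial\Omega=0$. Hence
\begin{equation}\label{eq:dsum}
\sum_i\partial\Omega_i=-\lambda\odot\partial\mu,
\end{equation}
and the right side is supported on $K(B,N)$.

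Suppose that $i$ is the largest index with $\partial\Omega_i\neq0$. The clique $X_i$ contains at most one edge of $K(B,N)$, by Lemma~\ref{lem:brace}. So for $v\notin T_i$ the $v$-th row of $\partial\Omega_i$ has at most one non-zero entry off the diagonal. Now $((\partial\Omega_i)x)_v=-(\Omega_if)_v\,a$, and the choice of $a$ gives $(\Omega_if)_v=0$. Thus the dependency $\Omega_if$ is supported on $T_i$, and is zero. It follows that $\partial\Omega_i$ is a stress. Its rows outside $T_i$ have at most two non-zero entries, so they vanish, and then so do its rows in $T_i$. This is a contradiction. By \eqref{eq:dsum}, $\partial\mu=0$, and differentiating $x(\mu)=0$ gives $f(\mu)=0$.

In part 2, part 1 gives $(\Omega-\lambda\odot\mu)\Delta=0$. For this stress, the graph $J$ of Lemma~\ref{lem:strain} consists of the edges of $K(B,N)$ on which $\Delta$ is non-zero. Since $F[B\cup N]$ has no triangle, $J$ is empty.
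\end{proof}

\section{Exceptional five-sets}\label{sec:exc}

Let $N$ be a five-set in a graph $H$, with dependency $\lambda$. We call the pair $(H,N)$ \emph{exceptional} in the following two cases.
\begin{description}
\item[Type I.] Every motion of $H$ satisfies $m(\lambda)=0$, but $N$ is not a clique of $\cl(H)$ and is not braced in $H$.
\item[Type II.] For some labelling $N=\{1,\dots,5\}$, the pairs $12,13,23,45$ lie in $\cl(H)$ and every motion of $H$ satisfies $m(\lambda)\cdot x_4=0$, but neither $4$ nor $5$ is adjacent in $\cl(H)$ to all of $1,2,3$.
\end{description}
In each case we refer to the condition on $m$ as the \emph{defining equation}. In type II we may subtract a trivial motion so that $m$ vanishes on $1,2,3$. The defining equation then reads $m_5\cdot x_4=0$, or equivalently $m_4\cdot x_5=0$. If the strains on $N$ of the motions of $H$ form a non-zero subspace of the space in Lemma~\ref{lem:fivepts}(iii), then $(H,N)$ is exceptional of type II.

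The goal of this section is to prove the following.

\begin{theorem}\label{thm:exc}
There are no exceptional pairs.
\end{theorem}

The proof is by induction on the number of vertices. The next lemma allows us to use Section~\ref{sec:cliques} within the induction.

\begin{lemma}\label{lem:local}
Suppose that there is no exceptional pair on fewer than $n$ vertices.
\begin{enumerate}
\item Let $v$ have degree at most five in a circuit $C$ on at most $n$ vertices. Then the strains on $N(v)$ of the motions of $C-v$ form a space of dimension $\deg(v)-4$, and $N[v]$ is a clique of $\cl(C)$.
\item Every closed graph on at most $n$ vertices is clique-stressed.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $M$ be the space of strains in part 1. Since $c_C(v)=\deg(v)-1$, the motions which extend to $v$ have codimension $\deg(v)-4$ in $\cM(C-v)$. If $\deg(v)=4$, then each $Q_m$ vanishes at every generic point, so $M=0$. If $\deg(v)=5$, then the conditions \eqref{eq:ext} have rank one on $M$, and it suffices to show that $\dim M=1$. Otherwise Lemma~\ref{lem:fivepts} applies. In case (i), $N(v)$ is braced in $C-v$, so $\dim M=1$ by Lemma~\ref{lem:brace}. In case (ii), four neighbours of $v$ form a clique of $\cl(C-v)$, so $C$ remains dependent when the fifth edge at $v$ is deleted. In case (iii), $(C-v,N(v))$ is exceptional. Each case is contradictory.

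For part 2, note that induced subgraphs of closed graphs are closed and that stresses of circuits span all stresses. Take the stress of a circuit $C$ in a closed graph, and take $v$ as in part 1. The dependencies of the five-subsets of $N[v]$ containing $v$ span $D(N[v])$. So we can cancel the $v$-th row by subtracting stresses of copies of $K_5$, and apply induction on the number of vertices.
\end{proof}

For the rest of this section, suppose that an exceptional pair exists, and let $n$ be the least number of vertices in one. Being exceptional depends only on $\cl(H)$. We call an exceptional pair $(H,N)$ on $n$ vertices \emph{minimal} if $H$ is independent and, in type II, contains the edges $12,13,23,45$. The choice of $n$ has the following consequence for such a pair.
\begin{equation}\label{eq:min}
\text{If $\emptyset\neq U\subseteq V\setminus N$, then some motion of $\cl(H)-U$ violates the defining equation.}
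\end{equation}

\subsection{Vertices of small degree}

Let $(H,N)$ be a minimal pair. A vertex $w$ is \emph{low} if $w\notin N$ and $\deg(w)\le5$. We write $N_w$ for its neighbourhood.

\begin{claim}\label{cl:low}
Let $w$ be low. Then $w$ has degree five, every motion of $H$ is linear on $N_w$, the set $N_w$ is not a clique of $\cl(H)$, and $\cl(H)-w=\cl(H-w)$. Moreover, a motion of $H-w$ is linear on $N_w$ if and only if it satisfies the defining equation, and these motions form a hyperplane $\cM_w$ of $\cM(H-w)$.
\end{claim}
\begin{proof}
Let $\cM_w$ be the span of the restrictions to $H-w$ of the motions of $H$, as $x_w$ ranges over all generic positions. Its members satisfy the defining equation, so \eqref{eq:min} gives
\begin{equation}\label{eq:chain}
\cM_w\subsetneq\cM(\cl(H)-w)\subseteq\cM(H-w).
\end{equation}
In particular, some motion of $\cl(H)-w$ does not extend to $w$. So $\deg(w)\ge4$ and $N_w$ is not a clique of $\cl(H)$.

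The conditions for extending to $w$ have the same solutions in $\cM_w$ as in $\cM(H-w)$, so their rank on $\cM_w$ is strictly smaller. This rank is not zero, since otherwise all strains on $N_w$ would vanish. Hence $\deg(w)=5$, the two ranks are one and two, and $\cM_w$ is a hyperplane. The second inclusion in \eqref{eq:chain} is therefore an equality, which means that $\cl(H)-w=\cl(H-w)$.

Let $M$ be the space of strains on $N_w$ of the members of $\cM_w$. Some non-zero member of $M$ satisfies \eqref{eq:ext}, so $\dim M\ge2$ and Lemma~\ref{lem:fivepts} applies. In case (ii), four vertices of $N_w$ form a clique of $\cl(H-w)$, and the rank on $\cM(H-w)$ is at most one, a contradiction.

Consider case (iii), with $N_w$ labelled as there. The strains on $N_w$ of the motions of $H-w$ form a space $M\oplus\C e^*$, and $e^*$ vanishes on $12,13,23,45$. Suppose that $(e^*_{i4},e^*_{i5})$ is a multiple of $(\beta_4,\beta_5)$ for each $i\in\{1,2,3\}$. Then $e^*=\alpha\beta$ with $\alpha$ supported on $\{1,2,3\}$. Since $e^*$ vanishes at the dependency of $N_w$, so does $\alpha$, and $e^*\in M$. Hence there is an $i$ for which it is not such a multiple. The strains on $N_w$ of the motions of $H-w+i4+i5$ are then the forms $\alpha\beta\in M$ with $\alpha_i=0$. This gives an exceptional pair of type II on $n-1$ vertices.

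So case (i) holds. The motions linear on $N_w$, and the motions satisfying the defining equation, form proper subspaces of $\cM(H-w)$ which contain $\cM_w$. Both therefore equal $\cM_w$.
\end{proof}

\begin{claim}\label{cl:N}
The vertices of $N$ have degree at least five in type I, and at least four in type II.
\end{claim}
\begin{proof}
\emph{Type I.} Suppose that $u\in N$ has degree at most four, and put $y=x_u$. For $m\in\cM(H-u)$, define $L_m$, $Q_m$ and $b_j(m)$ from the four-set $N-u$. An extension of $m$ to $H$ must have $m_u=L_my$, and so it satisfies $Q_m(y)=0$ and $b_j(m)\cdot y=0$ for all $j\in N(u)$. The motions which extend have codimension at most one, so these functionals have rank at most one. Since some extendable motion has $Q_m\neq0$, the forms $Q_m$ span a space of dimension at least two, and $\deg(u)=4$.

If $b_j=0$ for all $j\in N(u)$, then $N(u)$ braces $N$. So some $b=b_j$ is non-zero. By Lemma~\ref{lem:ratio}, the map $b$ has rank at least two, $Q_m=b(m)\pi$ for a fixed linear form $\pi\neq0$, and each $b_k$ with $k\in N(u)$ is a constant multiple of $b$. Adding a trivial motion changes neither $Q_m$ nor $b_k(m)$, so we may assume that $L_m=\pi\,b(m)^\top$. Then, for suitable constants $c_k$,
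\[
m_i=(b(m)\cdot x_i)\,\pi\quad(i\in N-u),\qquad m_k=c_k\,b(m)\quad(k\in N(u)).
\]
Let $Z$ be the set of vertices $i$ with $b(m)\cdot x_i=0$ for all $m$. Then $|Z|\le2$. The equations $m_i\cdot x_i=0$ show that $\pi\cdot x_i=0$ for $i\in N-u-Z$, and that $c_k=0$ for $k\in N(u)\setminus Z$. As $\pi$ cannot vanish at four vertices, $Z$ meets $N-u$, and $m$ vanishes on $Z\cap(N-u)$. So $c_k=0$ for at least three vertices $k\in N(u)$. At the vertices of $N-u-Z$, of which there are at least two, a general $m$ is a non-zero multiple of $\pi$. Three of the former vertices and two of the latter form an exceptional five-set of type II in $H-u$, a contradiction.

\emph{Type II.} If $\deg(4)\le3$, then every motion of $H-4$ extends. Normalising it to vanish on $1,2,3$, we get $m_5\cdot x_4=0$ for all generic $x_4$. So $m_5=0$, and $5$ is adjacent to $1,2,3$ in $\cl(H)$, a contradiction. The vertex $5$ is treated in the same way.

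If $\deg(1)=2$, then a non-zero motion supported on the vertex $1$ violates the defining equation. Suppose that $N(1)=\{2,3,j\}$, and write $[abcd]=\det(x_a,x_b,x_c,x_d)$. Let $m$ be a motion of $H-1$, normalised to vanish on $2$ and $3$. Its extension has $m_1\cdot x_4=-(m_j\cdot x_1)[1234]/[123j]$. We may take $\lambda_1=[2345]$ and $\lambda_5=[1234]$, so the defining equation becomes
\[
[2345]\,(m_j\cdot x_1)=[123j]\,(m_5\cdot x_4).
\]
This is an identity in $x_1$, so $m_j\cdot x_2=m_j\cdot x_3=0$. Thus $\{1,2,3,j\}$ is a clique of $\cl(H)$, and $j\notin\{4,5\}$. A motion of $H-1$ which vanishes on $j,2,3$ extends by $m_1=0$. Hence $(H-1,\{j,2,3,4,5\})$ is exceptional, a contradiction. The vertices $2$ and $3$ are symmetric to $1$.
\end{proof}

\subsection{The exchange argument}

Two vertices of degree five are \emph{twins} if they have the same neighbourhood. A low vertex $w$ is \emph{outer} if $N_w\ne N$.

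\begin{claim}\label{cl:exchange}
There is a minimal pair $(H,N)$ such that $N_w$ is braced in $H$ for every outer vertex $w$.
\end{claim}
\begin{proof}
If there is no pair of type I on $n$ vertices, this follows from Claim~\ref{cl:low}. Otherwise, for a minimal pair $(H,N)$ of type I, let $G$ be obtained from $H$ by adding a vertex $v$ with neighbourhood $N$. Choose the pair so that $G$ has as many pairs of twins as possible. Extending a motion of $H$ to $v$ imposes exactly one condition, so $G$ has a unique stress $\Omega$ up to scale.

Let $w$ be low in $H$. We first show that $(G-w,N_w)$ is also a minimal pair of type I. By Claim~\ref{cl:low}, a motion of $H-w$ extends to $v$ when it lies in $\cM_w$ and satisfies one further non-trivial condition, and only then. So $G-w$ is independent and all its motions are linear on $N_w$. The set $N_w$ is not a clique of $\cl(G-w)$, since $G$ would then have two independent stresses.

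Suppose that a set $B$ braces $N_w$ in $G-w$. The motions of $G-v$ are linear on $N$, and those of $G-w$ are linear on $N_w$. By duality, the rows of $\Omega$ at $v$ and $w$ are therefore dependencies of $N$ and $N_w$, both non-zero, and $\Omega_{vv}=\Omega_{ww}=0$. Let $m\in\cM_w$, and let $L$ and $L'$ be the matrices representing $m$ on $N$ and on $N_w$. Put $m_v=-L^\top x_v$ and $m_w=-L'^\top x_w$. Then $e(m)$ vanishes on the support of $\Omega$, so $\Omega m=0$. Lemmas~\ref{lem:K55} and \ref{lem:local} give
\[
0=m(\mu)=\sum_{j\in B}\mu_j\,(m_j+L'^\top x_j),
\]
where $\mu$ is the dependency of $B+w$. As $x_w$ varies, the vectors $(\mu_j)_{j\in B}$ span $\C^B$, while the other factors do not change. So $m_j=-L'^\top x_j$ for all $j\in B$. If $v\notin B$, then $B$ braces $N_w$ in $H$ and the quadric also passes through $x_w$, which is impossible. If $v\in B$, then $(L-L')^\top x_v=0$ for all generic $x_v$, so $L=L'$ and $B-v+w$ braces $N$ in $H$. This is again impossible, so $(G-w,N_w)$ is a minimal pair of type I.

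By Claim~\ref{cl:N}, the vertices of degree five in $G$ are $v$ and the low vertices of $H$. Any of them can play the role of $v$, so no two are adjacent, and we may assume that $v$ belongs to a smallest twin class. Let $w$ be outer. If $N_w$ is not braced in $H$, then $(H,N_w)$ is a minimal pair of type I. Its graph $G$ is obtained from the present one by deleting $v$ and adding a twin of $w$. This increases the number of pairs of twins, a contradiction.
\end{proof}

Fix a pair as in Claim~\ref{cl:exchange}. For an outer vertex $w$, let $B_w$ be the set which braces $N_w$. It contains $w$ and its twins, since they lie on the quadric.

\begin{claim}\label{cl:seven}
If $w$ is outer and $u\in N_w\setminus N$, then $\deg(u)\ge7$.
\end{claim}
\begin{proof}
Suppose that $\deg(u)\le6$. Put $R=N_w-u$, $B=B_w-w$, $H'=\cl(H)-u-w$ and $y=x_u$. The three edges from $u$ to $B$ lie in $\cl(H-w)$ and are independent over $H'$, while $r(H-w)\le r(H')+5$. So $\cl(H-w)$ is spanned by $H'$, these three edges, and $d\le2$ further edges $uu_1,\dots,uu_d$. By Lemma~\ref{lem:brace}, $u_k\notin B_w\cup N_w$.

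For $m\in\cM(H')$, define $L_m$, $Q_m$ and $b_k=b_{u_k}$ from the four-set $R$. Then $Q_m$ belongs to the three-dimensional space $\cQ$ of quadrics through $R\cup B$. An extension of $m$ to $H$ must have $m_u=L_my$, so $m$ extends if and only if
\begin{equation}\label{eq:four}
Q_m(x_w)=0,\qquad Q_m(y)=0,\qquad b_k(m)\cdot y=0\quad(1\le k\le d).
\end{equation}
Let $\cM$ be the span of the solutions, as $(y,x_w)$ ranges over all generic positions. It is defined over the field generated by the other coordinates, and it is a proper subspace of $\cM(H')$ by \eqref{eq:min}. Hence the $d+2$ functionals in \eqref{eq:four} are dependent on $\cM$. Put
\[
\cM(y)=\{m\in\cM:b_k(m)\cdot y=0\text{ for all }k\}.
\]
Varying $x_w$ shows that the forms $Q_m$, $m\in\cM(y)$, include the whole pencil of members of $\cQ$ through $y$. In particular, the first functional in \eqref{eq:four} is not involved in any dependence on $\cM$.

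Neither is the second. Otherwise there is an identity $Q_m(y')=\sum_kh_k(y')\,b_k(m)\cdot y'$ for $m\in\cM$, with rational functions $h_k$ which are regular at $y$. For $m\in\cM(y)$, the form $Q_m$ then vanishes on the common kernel of the $b_k(m)$. For general $m\in\cM(y)$ the quadric is non-singular, so this kernel is a projective line on it, and the line depends rationally on $m$. A non-singular quadratic form in four variables with a totally isotropic plane has square determinant. So $\det Q_m$ is the square of a rational function on $\cM(y)$. But the determinant has four simple zeros on the pencil through eight generic points.

Consequently the functionals $b_k(m)\cdot y$ are dependent on $\cM$, and
\begin{equation}\label{eq:net}
\{Q_m:m\in\cM(y)\}=\cQ .
\end{equation}
Since $Q_m(x_{u_k})=b_k(m)\cdot x_{u_k}$, the map $b_k$ is non-zero on $\cM(y)$, and so it has rank at least two on $\cM$. It follows that $d=2$, and Lemma~\ref{lem:ratio} gives $b_2=c\,b_1$ on $\cM$ for a constant $c\ne0$. The functionals \eqref{eq:four} have rank three on $\cM$, so $\cM$ is the kernel of a single functional $\varphi$ on $\cM(H')$. Thus, for a fixed $\pi\in\C^4$,
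\begin{equation}\label{eq:pi}
b_2(m)-c\,b_1(m)=\varphi(m)\,\pi\qquad(m\in\cM(H')).
\end{equation}
Put $p=x_{u_2}-c\,x_{u_1}$. For $m\in\cM$ we have $m_{u_2}-c\,m_{u_1}=-L_m^\top p$, and hence
\[
Q_m(p)=c\,e(m)_{u_1u_2}.
\]
No non-zero member of $\cQ$ contains the line through $x_{u_1}$ and $x_{u_2}$. By \eqref{eq:net}, the three functionals $Q_m(x_{u_1})$, $Q_m(x_{u_2})$ and $Q_m(p)$ are therefore independent on $\cM(y)$. The first two are determined by $b_1(m)$, so $b_1$ has rank at least three on $\cM$.

For $i\in R$, let $\psi_i$ be the functional $m\mapsto b_1(m)\cdot x_i$ on $\cM$. Call a pair $\{i,i'\}\subseteq R$ \emph{admissible} if $\psi_i$ and $\psi_{i'}$ are independent, and $\pi\cdot x_i$ and $\pi\cdot x_{i'}$ are both zero or both non-zero. For such a pair, choose $z'\in\C^{\{i,i'\}}$ with non-zero entries and $\pi\cdot x(z')=0$. By \eqref{eq:Qb} and \eqref{eq:pi}, Lemma~\ref{lem:minor} applies to $H'$ with $I=\{u_1,u_2\}$, $I'=\{i,i'\}$ and $z=(-c,1)$. The special motion is any $m\in\cM$ with $(\psi_i(m),\psi_{i'}(m))=(z'_{i'},-z'_i)$. We conclude that $u_1u_2\in\cl(H'\cup K(I,I'))$, and so
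\begin{equation}\label{eq:span}
\text{the functional $Q_m(p)$ on $\cM$ lies in the span of $\psi_i$ and $\psi_{i'}$.}
\end{equation}

Three of the $\psi_i$ are independent, so an admissible pair exists. Hence $Q_m(p)$ is also determined by $b_1(m)$. Thus $b_1$ has rank three on $\cM(y)$ and rank four on $\cM$, and all four $\psi_i$ are independent. Now $R$ contains two disjoint admissible pairs or a triangle of admissible pairs. In either case the spans in \eqref{eq:span} have zero intersection. So $Q_m(p)=0$ on $\cM$, a contradiction.
\end{proof}

\subsection{Discharging}

\begin{proof}[Proof of Theorem~\ref{thm:exc}]
We continue with the pair fixed above. By Claim~\ref{cl:seven}, no two low vertices are adjacent. For a vertex $u$ which is not low, let $t(u)$ be the number of its low neighbours and $d(u)$ the number of its other neighbours. A \emph{class} is a maximal set of outer vertices with the same neighbourhood. We need two observations about an outer vertex $w$.

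\smallskip
\noindent(a) \emph{Every outer vertex $w'\in B_w$ belongs to the class of $w$.}
The members of $\cM_{w'}$ are linear on $N_w$ and on $N_{w'}$. Let $Q_m$ and $Q'_m$ be the corresponding quadrics. For generic $y=x_{w'}$, the equation $Q'_m(y)=0$ means that $m$ extends to $H$, and so it implies $Q_m(y)=0$. The forms $Q'_m$ include two distinct non-singular quadrics, so $Q$ is a constant multiple of $Q'$ by Lemma~\ref{lem:ratio}. Hence $B_w\cup N_w=B_{w'}\cup N_{w'}$, and Lemma~\ref{lem:brace} gives $N_w=N_{w'}$.

\smallskip
\noindent(b) \emph{If $u\in N_w$, $b\in B_w$ and $ub\notin E(H)$, then $d(u)\ge3$.}
By Claim~\ref{cl:low}, the unique circuit in $H+ub$ contains no low vertex other than possibly $b$. The vertex $u$ has degree at least four in this circuit.

\smallskip
Give each vertex $u$ which is not low the charge
\[
\deg(u)-6-\tfrac15t(u)=d(u)+\tfrac45t(u)-6 .
\]
Since $H$ is independent and not rigid, the total charge is $2|E(H)|-6n\le-14$.

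Call $u\notin N$ \emph{special} if its charge is negative. By Claim~\ref{cl:seven}, a special vertex has degree seven and $d(u)\le1$. If $w$ is a low neighbour of $u$, then $B_w\subseteq N(u)$ by (b). By (a), $B_w$ is either a class of size four, or a class of size three together with the unique neighbour of $u$ which is not low. It follows that $N(u)$ consists of two classes of size three and one further vertex, and that the charge of $u$ is $-\frac15$.

Call a vertex $b$ which is not low a \emph{hub} if there are $h\ge2$ classes of the form $B_w-b$ and of size three. Let $Y_b$ be the union of their neighbourhoods. By Claim~\ref{cl:low}, the star joining $b$ to $Y_b$ lies in the closure of the graph obtained from $H$ by deleting all low vertices. So this star and the $15h$ edges at the $h$ classes form an independent graph. Hence $15h+|Y_b|\le3(3h+|Y_b|+1)-6$, which gives $|Y_b|\ge3h+2$. Each special neighbour of $b$ lies in two of the $h$ neighbourhoods, so the number of special neighbours is at most
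\[
5h-|Y_b|\le|Y_b|-6 .
\]

We redistribute the charge by two rules. First, each vertex of $Y_b$ which is not adjacent to the hub $b$ gives $\frac15$ to $b$. Second, each hub gives $\frac15$ to each of its special neighbours.

Under the first rule, a vertex $u$ makes at most $\lfloor t(u)/3\rfloor$ payments, so it retains at least
\begin{equation}\label{eq:charge}
d(u)+\tfrac{11}{15}t(u)-6 .
\end{equation}
If $u\notin N$ makes a payment, then $d(u)\ge3$ by (b), $t(u)\ge3$ and $\deg(u)\ge7$. So \eqref{eq:charge} is positive unless $(d(u),t(u))=(3,4)$, in which case $u$ makes one payment and retains $0$.

A hub $b$ receives at least $(|Y_b|-d(b))/5$ under the first rule and pays at most $(|Y_b|-6)/5$ under the second. Its net loss as a hub is thus at most $(d(b)-6)/5$. When this is positive, it is covered by \eqref{eq:charge}. Each special vertex receives $\frac15$.

So every vertex outside $N$ ends with non-negative charge, and every vertex of $N$ ends with at least the minimum of $0$ and \eqref{eq:charge}. We now apply Claim~\ref{cl:N}. In type I, each vertex of $N$ ends with at least $-\frac73$. In type II, each has $d(u)\ge1$ and so ends with at least $-\frac{14}5$, and the inequality is strict for the vertices $1,2,3$, which have $d(u)\geq 2$. In both cases the total charge exceeds $-14$, a contradiction.
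\end{proof}

\begin{remark}\label{rem:dress}
Lemma~\ref{lem:local} now holds for all $n$. With Lemmas~\ref{lem:split} and \ref{lem:shell}, it gives $r(F)=\val_F(\cX(F))$ for every closed graph $F$. This is the rank formula conjectured by Dress, whose cofactor analogue is \cite[Theorem~6.3]{cjt}; see also \cite{jjv}. For us it is only a step towards global rigidity, where the full statement of Theorem~\ref{thm:exc} is needed.
\end{remark}

\section{Characterisation of globally rigid graphs}\label{sec:main}

The goal of this section is to prove our two main results.

\begin{theorem}\label{thm:main}
A graph $G=(V,E)$ on $n\ge5$ vertices is globally rigid in $\R^3$ if and only if
\begin{enumerate}
\item $G$ is $4$-connected,
\item $G$ is not $K_{5,5}$, and
\item $\val_G(\cX)\ge3n-5$ for every $2$-thin, $4$-shellable family $\cX\ne\{V\}$ of subsets of $V$ of size at least five.
\end{enumerate}
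\end{theorem}

\begin{theorem}\label{thm:five}
A $5$-connected graph other than $K_{5,5}$ is globally rigid in $\R^3$ if and only if it is redundantly rigid in $\R^3$.
\end{theorem}

\subsection{Maximal graphs which are not globally rigid}

In this subsection, $G=(V,E)$ has $n\ge5$ vertices and is not globally rigid, but adding any edge makes it globally rigid. Then $G$ is rigid. Otherwise we could add a bridge, and a graph with a bridge is not globally rigid \cite{hend}. Write $\cK=\cK(G)$.

By Theorem~\ref{thm:ght}, some $x'$ is equivalent but not congruent to $x$. Put
\[
\Delta_{ij}=x'_i\cdot x'_j-x_i\cdot x_j .
\]
The columns of $\Delta$ belong to $\cK$. By the maximality of $G$,
\begin{equation}\label{eq:zero}
\Delta_{ij}=0\quad\text{if and only if}\quad ij\in E\text{ or }i=j .
\end{equation}
Since $G$ is rigid, the products $x_i\cdot x_j$ on the edges and the diagonal have transcendence degree $4n-6$. This is the dimension of the irreducible variety of symmetric matrices of rank at most four. Hence the Gram matrix of $x'$ is a generic point of this variety, and we may assume that $x'$ is generic.

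The next lemma uses the algebraic independence of one vertex from the rest of the framework, in the spirit of \cite{tan} and of the body-bar argument in \cite{ckst}. In those arguments the rest of the framework is rigid, whereas here it retains one degree of freedom.

\begin{lemma}\label{lem:types}
Let $C\subseteq G$ be a circuit with stress $\Omega$, and let $v$ be a vertex of degree at most five in $C$, with neighbourhood $N$ in $C$. Then one of the following holds:
\begin{enumerate}
\item $N+v$ is a clique of $G$;
\item some copy of $K_{5,5}$ in $G[V(C)]$ has a stress with the same $v$-th row as $\Omega$;
\item $N$ can be labelled $\{1,\dots,5\}$ so that $\{v,1,2,3\}$ is a clique of $G$ and each of $4,5$ has a non-neighbour in $\{1,2,3\}$. Moreover, every map equivalent to $x$ is congruent to $x$ or to $x'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose first that $\Omega_{vv}=0$. Then $|N|=5$ and the $v$-th row of $\Omega$ is a dependency $\lambda$ of $N$. Pairing $\Omega$ with a strain shows that $m(\lambda)\cdot x_v=0$ for every motion of $C-v$, so $m(\lambda)=0$ by genericity. By Lemma~\ref{lem:local}, $N$ is not a clique of $\cl(C-v)$. By Theorem~\ref{thm:exc}, some set $B$ braces $N$ in $C-v$. Lemma~\ref{lem:K55} and \eqref{eq:zero} give $K(B+v,N)\subseteq G$, and this graph has the stress $\lambda\odot\mu$. So statement 2 holds.

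Now suppose that $\Omega_{vv}\ne0$ and that statement 1 fails. Put $\omega_j=-\Omega_{vj}/\Omega_{vv}\neq0$ for $j\in N$. Then $x_v=x(\omega)$. The restriction $\Delta_N$ of $\Delta$ to $N\times N$ is non-zero, and $\Omega\Delta=0$ gives $\Delta_N\omega=0$. Let $P$ be the kernel of $\Delta_N$, let $k_0$ be the field generated by the coordinates of the points $x_u$ with $u\ne v$, and let $k=k_0(\Delta_N)$.

By Lemma~\ref{lem:local} applied to the generic map $x'$, the transcendence degree of $k$ over $k_0$ is at most $|N|-4$. So $x_v$ has transcendence degree at least $8-|N|$ over $k$. But $x_v$ lies in the space $x(P)$, which is defined over $k$. A non-zero symmetric matrix with zero diagonal has rank at least two, so $\dim P\le|N|-2$. It follows that $|N|=5$, that $\dim P=\dim x(P)=3$, that $\omega$ is a generic point of $P$ over $k$, and that $k$ is transcendental over $k_0$.

Thus $\Delta_N=\alpha\beta$ for linear forms $\alpha,\beta$ with disjoint supports, and $P=\ker\alpha\cap\ker\beta$. Each support has size at least two, since $\omega\in P$. By \eqref{eq:zero}, the non-edges of $G[N]$ form the complete bipartite graph between the two supports. We may therefore label $N$, independently of $x'$, so that $\beta$ has support $\{4,5\}$. This proves the first sentence of statement 3.

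We next show that $\Delta_N$ is determined by $x$. The form $\beta$ is determined up to scale by $\beta(\omega)=0$. Let $\lambda$ be the dependency of $N$. Then $\beta(\lambda)\ne0$, since otherwise subtracting a multiple of $\lambda$ from $\omega$ would put $x_v$ in the span of $x_1,x_2,x_3$.

By Lemma~\ref{lem:local}, the strains on $N$ of the motions of $C-v$ are the multiples of one form $e\neq0$, defined over $k_0$. It vanishes on every edge $ij$ of $G[N]$. Otherwise $N$ would be a clique of $\cl(C-v+ij)$, and $k$ would be algebraic over $k_0$. Let $\Omega_v$ be the $v$-th column of $\Omega$. Pairing the stress $\Omega-\Omega_v\Omega_v^\top/\Omega_{vv}$ of $(C-v)\cup K(N)$ with the strain of a motion of $C-v$ gives $e(\omega)=0$. As $\omega$ is generic in $P$, the form $e$ vanishes on $P$. Hence the linear form
\[
\gamma(a)=\sum_{i=1}^3a_i(e_{i4}\omega_4+e_{i5}\omega_5)
\]
vanishes on $\ker\alpha$, so it is a multiple of $\alpha$. If $\gamma=0$, then $e=\alpha'\beta$ with $\alpha'$ supported on $\{1,2,3\}$, and $e(\lambda)=0$ gives $\alpha'(\lambda)=0$. Then $(C-v,N)$ is exceptional of type II, contrary to Theorem~\ref{thm:exc}. So $\gamma\ne0$, and $\alpha$ is determined by $x$ up to scale.

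Let $g$ be the Gram matrix of $x$ on $N$. It has rank four and kernel $\C\lambda$. The Gram matrix of any map equivalent to $x$ has the form $g+t\alpha\beta$ on $N$, and is singular. The polynomial $\det(g+t\alpha\beta)$ has degree at most two and no constant term. Up to non-zero factors, its coefficients of $t$ and $t^2$ are $\alpha(\lambda)\beta(\lambda)$ and $\det(g|_P)$. If the first is zero, then $x(P)=x(\ker\alpha)$ is spanned by the generic vectors $x_v,x_4,x_5$, so the second is non-zero. Hence there is at most one non-zero root.

If $x''$ is equivalent but not congruent to $x$, it therefore has the same Gram matrix as $x'$ on $N$. As $N$ contains a non-edge and $x'$ is generic, the maximality of $G$ shows that $x''$ is congruent to $x'$.
\end{proof}

For a clique $Z$ of size four, there is a unique orthogonal matrix $T_Z$ with $x'_i=T_Zx_i$ for all $i\in Z$. We call $\det T_Z=\pm1$ the \emph{sign} of $Z$.

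\begin{lemma}\label{lem:sign}
Suppose that every map equivalent to $x$ is congruent to $x$ or to $x'$. Then the union of any two cliques of size four with the same sign is a clique.
\end{lemma}
\begin{proof}
Let $Z,Z'$ be such cliques. For $z:V\to\C^4$, let $\rho(z)=\det(z|_Z)/\det(z|_{Z'})$, and let $\Phi(z)$ be the list of the products $z_i\cdot z_j$ on the edges and the diagonal. The function $\rho$ is a rational function of the Gram matrix of $z$, and $\rho(x')=\rho(x)$. An automorphism of $\C$ fixing $\Phi(x)$ sends $x$ to an equivalent map, and so it fixes $\rho(x)$. Thus $\rho(x)\in\Q(\Phi(x))$. By genericity, $\rho=R\circ\Phi$ for a rational function $R$ which is regular at $\Phi(x)$.

Let $\Lambda$ be the linear span of the matrices $f\odot f'$, for $f,f'\in\cK$, restricted to the edges and the diagonal. Then $\Phi$ maps $\cK^4$ into $\Lambda$. Its differential at $x$ is onto by Lemma~\ref{lem:diff}, so its image is dense in $\Lambda$. Taking the $Z\times Z$ block defines a linear map from $\Lambda$ onto the symmetric $4\times4$ matrices. So the determinant $\delta_Z$ of this block is an irreducible polynomial on $\Lambda$, and so is $\delta_{Z'}$. On $\Lambda$ we have $R^2=\delta_Z/\delta_{Z'}$, and unique factorisation shows that $R$ is constant there.

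Hence $\det(z|_Z)$ and $\det(z|_{Z'})$ are proportional on $\cK^4$. It follows that a member of $\cK$ which vanishes on $Z$ also vanishes on $Z'$. Applying this to the coordinates of $x'_i-T_Zx_i$ gives $x'_i=T_Zx_i$ on $Z\cup Z'$. This set is a clique by \eqref{eq:zero}.
\end{proof}

\begin{lemma}\label{lem:gen}
For every $W\subseteq V$, the space $S(G[W])$ is spanned by the stresses of the copies of $K_5$ and $K_{5,5}$ in $G[W]$.
\end{lemma}
\begin{proof}
Let $W$ be a minimal counterexample, and call a stress of $G[W]$ \emph{bad} if it is not in the span. Every circuit $C$ with a bad stress has vertex set $W$. In cases 1 and 2 of Lemma~\ref{lem:types}, we could cancel the $v$-th row of this stress and obtain a bad stress on $W-v$. So case 3 holds at every vertex of degree at most five in $C$. Since $C$ has at most $3|W|-5$ edges, there are at least ten such vertices.

In particular, Lemma~\ref{lem:sign} applies. Let $X_+$ and $X_-$ be the unions of the cliques of size four in $G[W]$ with positive and negative sign. They are cliques, one of them possibly empty, and $|X_+\cap X_-|\le3$. Put $U=X_+\cup X_-$ and $G_0=K(X_+)\cup K(X_-)$. Then $r(G_0)=3|U|-6-s$, where $s\le6$ in general and $s\le3$ if $X_+\cap X_-\ne\emptyset$.

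Choose a bad stress for which the set $E'$ of supporting edges outside $G_0$ is minimal. We may take it to be the stress of a circuit $C$. The stresses of $G_0\cup E'$, restricted to $E'$, span a space of dimension at most one. Otherwise our stress would be a linear combination of two stresses with smaller support in $E'$, and one of them would be bad. Hence $r(G_0)+|E'|-1\le3|W|-6$, that is,
\[
|E'|\le3|W\setminus U|+1+s .
\]
The vertices of $W\setminus U$ have degree at least six in $C$. So the edges of $E'$ have at most $2+2s$ ends in $U$.

Let $v\notin X_+\cap X_-$ have degree five in $C$, say $v\in X_+$. In the notation of Lemma~\ref{lem:types}, $\{v,1,2,3\}\subseteq X_+$ and $4,5\notin X_+$, so two edges of $E'$ end at $v$. If $X_+\cap X_-=\emptyset$, this gives $20\le2+2s\le14$. Otherwise it gives $14\le2+2s\le8$. Both are contradictions.
\end{proof}

\begin{lemma}\label{lem:merge}
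If $G$ is $4$-connected and is not $K_{5,5}$, then $G$ is clique-stressed and $\cX(G)$ is $2$-thin.
\end{lemma}
\begin{proof}
We first observe that
\begin{equation}\label{eq:inj}
\text{if $G[U]$ is rigid but not complete, then restriction to $U$ is injective on $\cK$.}
\end{equation}
Indeed, $S(G\cup K(U))=S(G)+S(U)$. So a member of $\cK$ which vanishes on $U$ belongs to $\cK(G\cup K(U))$. This graph is globally rigid, so the member is linear on $V$, and hence zero.

Let $X,X'\in\cX(G)$ be distinct, with $|X\cap X'|\ge3$. The members of $\cK$ are linear on $X$ and on $X'$. By \eqref{eq:inj} and Theorem~\ref{thm:ght}, $\dim\cK=5$ and $|X\cap X'|=3$. The matrix $\Delta$ induces a non-zero quadratic form on the five-dimensional space $\C^V/\cK^\perp$. It vanishes on the images $A$ and $A'$ of $\C^X$ and $\C^{X'}$, which are distinct hyperplanes. So it is the product of their equations. Since $\Delta$ has zero diagonal, the image of each vertex lies in $A$ or $A'$. By \eqref{eq:zero} and the maximality of the cliques, the vertices with image in $A$ and $A'$ are exactly those of $X$ and $X'$, and no edge joins $X\setminus X'$ to $X'\setminus X$. So $X\cap X'$ separates $G$, a contradiction. Thus $\cX(G)$ is $2$-thin.

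By Lemma~\ref{lem:gen}, it remains to show that the vertex set of each copy $K(A,B)$ of $K_{5,5}$ in $G$ is a clique. Suppose not. The stress of this copy annihilates $x'$, so $x'_i=Tx_i$ on $A$ and $x'_j=T'x_j$ on $B$ for some matrices $T,T'$. The edges give $T^\top T'=I$. The matrix $Q=T^\top T-I$ is non-zero, the points of $A$ lie on the quadric $Q$, and those of $B$ lie on the quadric $(I+Q)^{-1}-I$. The ten points have transcendence degree $40$, and at most $30$ over the entries of $Q$. So the ten entries of $Q$ are algebraically independent, and the points are independent generic points of their quadrics. In particular, $G[A\cup B]=K(A,B)$, and $T-T'=T'Q$ is invertible. Put
\[
a_u=(T-T')^{-1}(x'_u-T'x_u)\qquad(u\in V).
\]
The columns of $a$ belong to $\cK$, with $a=x$ on $A$ and $a=0$ on $B$.

Let $R$ be the matrix of any quadric through the points of $A$. By Lemma~\ref{lem:diff}, the matrix $(a_i^\top Ra_j)$ agrees on the edges and the diagonal with $e(m)$, for some $m$ with columns in $\cK$. This $m$ is a motion of $K(A,B)$, so it is trivial on $A\cup B$. By \eqref{eq:inj} it is trivial on $V$. Hence $a_u^\top Ra_u=0$ for all $u\in V$. Five generic points of projective $3$-space are cut out by quadrics, so $a_u$ is a multiple of some $x_i$ with $i\in A$. In the same way, $x_u-a_u$ is a multiple of some $x_j$ with $j\in B$. By genericity, $u\in A\cup B$. Thus $G=K_{5,5}$, a contradiction.
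\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $G$ is globally rigid. Condition 1 is due to Hendrickson \cite{hend}, and condition 2 to Connelly \cite{con91}. Suppose that $\cX=\{X_1,\dots,X_k\}$ violates condition 3. Since $G$ is rigid, equality holds in Lemma~\ref{lem:split}, and so $S(G)\subseteq\bigoplus_iS(X_i)$. Every function which is linear on each $X_i$ then belongs to $\cK(G)$. Hence
\[
\dim\cK(G)\ge n-\sum_i(|X_i|-4)=\Big|V\setminus\bigcup_iX_i\Big|+\sum_i(4-|T_i|).
\]
The right side is at least five. For $k\le1$ this follows from $n\ge5$ and $\cX\ne\{V\}$, and for $k\ge2$ it follows from $|T_1|=0$ and $|T_2|\le2$. This contradicts Theorem~\ref{thm:ght}.

Conversely, suppose that $G$ satisfies the three conditions but is not globally rigid. Add edges to obtain a maximal graph $G^*$ on $V$ which is not globally rigid. It is $4$-connected. It is not $K_{5,5}$, because a proper spanning subgraph of $K_{5,5}$ has at most $3n-6$ edges and violates condition 3 for $\cX=\emptyset$. By Lemma~\ref{lem:merge}, $G^*$ is clique-stressed and $\cX=\cX(G^*)$ is $2$-thin. By \eqref{eq:zero} and Lemma~\ref{lem:shell}, $\cX$ is $4$-shellable. Also $\cX\ne\{V\}$, as $G^*$ is not complete. Lemma~\ref{lem:split} now gives
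\[
\val_G(\cX)\le\val_{G^*}(\cX)=r(G^*)=3n-6,
\]
contrary to condition 3.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:five}]
Necessity is Hendrickson's theorem. Let $G$ be $5$-connected and redundantly rigid, and suppose that $\cX=\{X_1,\dots,X_k\}$ violates condition 3 of Theorem~\ref{thm:main}. As above, $S(G)\subseteq\bigoplus_iS(X_i)$. Every edge lies in the support of a stress, so every edge lies in some $X_i$. As $\cX\ne\{V\}$, we have $k\ge2$. The set $T_k$ has at most four vertices and separates $X_k\setminus T_k$ from $X_1\setminus X_k$, a contradiction. So Theorem~\ref{thm:main} applies.
\end{proof}

\section{Further comments and future work}\label{sec:future}

A $4$-shellable family has at most $n$ members. Theorem~\ref{thm:main} therefore provides a short combinatorial certificate whenever a graph is not globally rigid in $\R^3$. Together with the randomised test of \cite{ght}, this places the recognition problem in $\mathrm{NP}\cap\mathrm{coNP}$. Our proof does not give a deterministic polynomial-time algorithm for finding such a family.

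It is natural to ask for a corresponding description of the globally linked pairs of vertices in $\R^3$, which are conjectured to be the stress-linked pairs \cite{gar}. Lemmas~\ref{lem:types} and \ref{lem:sign} use maximality among all graphs which are not globally rigid, so they would have to be adapted to a prescribed pair.

Another direction is the forced-symmetric setting of \cite{ckst}, of which we have treated the case of the trivial group. For larger groups there are fewer trivial motions, and the counting arguments above lose the deficit on which they rely. A different obstacle appears when $d\ge4$. The edge count then guarantees only a vertex of degree at most $2d-1$ in a circuit, whereas our local analysis concerns degree $d+2$.

\appendix
\section{Proof of Lemma~\ref{lem:count}}\label{app}

We use ear decompositions of connected matroids, as in \cite{jj,cjt}.

\begin{proof}
First let $Y$ be a graph without bridges or isolated vertices whose rigidity matroid is connected. We show that
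\begin{equation}\label{eq:ear}
\sum_vc_Y(v)\le2r(Y)-|V(Y)|+2 .
\end{equation}
Let $s(v)=\deg(v)-c_Y(v)$, the dimension of the space of $v$-th rows of stresses. Then \eqref{eq:ear} says that $\sum_vs(v)\ge2\dim S(Y)+|V(Y)|-2$. This holds with equality for a circuit. A connected matroid can be built from a circuit by successively adding circuits, each of which contains an old element and raises the nullity by exactly one \cite[Section~5]{jj}. Such a step raises $s(v)$ by at least one at every vertex incident with a new edge. These vertices include all the new ones and, since circuits are $2$-connected, at least two old ones. So the inequality is preserved.

Now consider $Z$. Every circuit lies in a block, so we may replace $Z$ by an end block, provided that we find a suitable vertex other than one specified vertex $v_0$. Let $Z$ have $n$ vertices, and let $Z_1,\dots,Z_k$ be the connected components of its matroid. Let $k_v$ be the number of these containing $v$, and let $n_1$ be the number of vertices with $k_v=1$. Both $r$ and $c$ are additive over the components. If $k\ge2$, then each $Z_i$ shares at least two vertices with the others, by $2$-connectivity. So in all cases $2k\le2+\sum_{v:\,k_v\ge2}k_v$. Summing \eqref{eq:ear} gives
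\[
\sum_vc_Z(v)\le2r(Z)-\sum_vk_v+2k\le6n-n_1-10 .
\]
On the other hand, $c_Z(v)\ge3k_v$ for every $v$. If $c_Z(v)\ge5$ for all $v\ne v_0$, then the left side is at least $6n-n_1-2$, a contradiction.
\end{proof}

\end{document}
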